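\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rad}{rad}
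\DeclareMathOperator{\rk}{rk}

\newtheorem{LEM}{Lemma}[section]
\newtheorem{THM}[LEM]{Theorem}
\newtheorem{PROP}[LEM]{Proposition}
\newtheorem{COR}[LEM]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[LEM]{Definition}

\begin{document}

\title[Non-commutative deformations of rational curves]{Growth and centres of non-commutative deformations of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a connected union of smooth rational curves in a variety $X$ and $A$ the algebra of non-commutative deformations of its components. The dimension and the singularities of $X$ are arbitrary, and $C$ is not assumed to be contractible.

We prove that the growth of $A$ is either polynomial or exponential. It is polynomial if and only if $\chi(\mathcal{O}_W)\geq 0$ for every subscheme $W$ supported on $C$.

We show that if $A$ is a finite module over its centre, then $C$ is a fibre of a contraction of its formal neighbourhood. The converse holds for all contractions $f$ with $Rf_*\mathcal{O}=\mathcal{O}$ and for a class of flat fibrations of genus one.

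We conclude that, for $K_X$-non-positive curves on a smooth variety in characteristic zero, the algebra $A$ decides whether a birational contraction or a fibration into rational curves exists. The Krull dimension of the centre tells small contractions, divisorial contractions, and fibrations of genus zero and one apart.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper, we recover the geometry around a curve from its non-commutative deformations. Let $C=\bigcup_{i=1}^n C_i$ be a connected union of smooth rational curves in a variety $X$. Non-commutative deformations \cite{Laudal, Kaw18} of the collection $\{\oO_{C_i}(-1)\}$ are governed by a complete algebra $A$ with radical $\fr$. A.~Bodzenta and A.~Bondal described them categorically in \cite{BB20}: the deformation functor is ind-represented by the extension closure $\fF$ of the collection, which is the category of finite dimensional nilpotent $A$-modules. If $C$ is a fibre of a morphism $f$ with $Rf_*\oO=\oO$, they identified $\fF$ with the null-category of $f$ with support in $C$. In that situation $A$ is the contraction algebra of W.~Donovan and M.~Wemyss \cite{DW16}, and it detects the locus over which $f$ is not an isomorphism \cite{DW19}.

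These geometric results start from a given contraction. However, $\fF$ and $A$ are defined for every $C$, and we ask what they say when no contraction is known to exist.

The model is a configuration of $(-2)$-curves on a smooth surface. Its intersection form is negative definite, semi-definite or indefinite. Accordingly, the curve can be contracted \cite{Art62}, has the numerical type of a Kodaira fibre, or is not a fibre at all. The preprojective algebra of the dual graph is, respectively, finite dimensional, of quadratic growth, or of exponential growth. In higher dimension there is no intersection form on curves, but the number $\chi(\oO_W)$, which equals $-W^2/2$ in the model, still makes sense. We call $C\subset X$ \emph{semi-definite} if $\chi(\oO_W)\geq 0$ for every closed subscheme $W\subset X$ supported on $C$.

\vspace{0.3cm}
\noindent
\textbf{Theorem A.}
\textit{(see Theorem \ref{thm_growth})
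If $C\subset X$ is semi-definite, then $\dim_\kk A/\fr^l=O(l^{\,2\dim X-1})$. Otherwise, $\dim_\kk A/\fr^l$ grows exponentially in $l$.}
\vspace{0.3cm}

Thus intermediate growth never occurs, and the $\mathfrak{J}$-dimension of $A$ in the sense of G.~Brown and M.~Wemyss \cite{BW24} is either infinite or less than $2\dim X$.

Polynomial growth does not make $C$ a fibre: a cycle of $(-2)$-curves with non-torsion normal bundle is semi-definite and is not one. What produces functions on the formal neighbourhood $\hX$ of $C$ is the centre of $A$. By a \emph{contraction with fibre $C$} we mean a projective morphism $f\colon Y\to \Spec R$ to the spectrum of a complete Noetherian local ring, such that $f_*\oO_Y=\oO$ and $\hX$ is the completion of $Y$ along the closed fibre. It need not be birational. We call it \emph{acyclic} if $R^1f_*\oO_Y=0$.

\vspace{0.3cm}
\noindent
\textbf{Theorem B.}
\textit{(see Theorem \ref{thm_contraction} and Proposition \ref{prop_acyclic})
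If $A$ is a finite module over its centre, then $C$ is a fibre of a contraction. Either this contraction is acyclic, or $C$ is the support of a Gorenstein curve of genus one with trivial dualizing sheaf. Conversely, if $C$ is a fibre of an acyclic contraction, then $A$ is finite over its centre.}
\vspace{0.3cm}

Theorems A and B hold in every characteristic and with no assumption on the singularities or the canonical class of $X$. The second alternative does occur: we prove in Proposition \ref{prop_flat} that $A$ is finite over its centre for a class of flat fibrations of genus one. Some restriction in the converse is necessary, because by Theorem A a fibre of arithmetic genus at least two forces exponential growth. In the setting of the minimal model programme we get a criterion in terms of $A$ alone.

\vspace{0.3cm}
\noindent
\textbf{Theorem C.}
\textit{(see Theorem \ref{thm_smooth})
Let $X$ be a smooth variety in characteristic zero with $K_X\cdot C_i\leq 0$ for all $i$. If $A$ is finite over its centre, denote by $d$ the Krull dimension of the centre.
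\begin{enumerate}
\item $C$ is a fibre of a birational contraction if and only if $A$ is finite over its centre and $d\leq \dim X-2$. The exceptional locus then has dimension $d+1$.
\item $C$ is a fibre of a fibration into curves of genus zero if and only if $A$ is finite over its centre and $d=\dim X-1$.
\item If $A$ is finite over its centre and $d\geq \dim X$, then $C$ is a fibre of a fibration into curves of genus one.
\end{enumerate}}
\vspace{0.3cm}

Criteria for contractibility by sequences of defining ideals were given by J.~Jim\'enez for a smooth curve \cite{Jim92} and by T.~Zerger for chains of curves of length one on a threefold \cite{Zer03}. Z.~Hua and B.~Keller asked for infinitesimal criteria in \cite{HK}. Y.~Kawamata \cite{Kaw20} and G.~Brown and M.~Wemyss \cite[Conjecture 1.5]{BW23} conjectured that rational curves on a Calabi--Yau threefold can be contracted when $A$ is finite dimensional. This prediction guided the recent classification of smooth threefold flops, see \cite{Wem26}. For formal neighbourhoods it is the special case $d=0$ of our results, see Corollary \ref{cor_finite}. Our main concern is the case $d>0$, in which the curves move and the contraction has to be built together with a base of positive dimension. All contractions in this paper are formal. We do not discuss their convergence, and we do not determine for which non-flat fibrations of genus one the algebra $A$ is finite over its centre.

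The idea behind Theorem B is that a central element of $A$ is an endomorphism of the identity functor of $\fF$. Hence it acts by a rational function on every object of $\fF$ which is generically a line bundle on its support. We enlarge $C_1$ by a version of H.~Laufer's computation sequence \cite{Lau72}. As long as the genus stays zero, ideal sheaves of points are such objects. When the genus becomes one, we use a generic line bundle of degree zero, which does not lie in $\fF$ but degenerates to an object of $\fF$. Higher genus gives a family over a free algebra, on which the centre can only act by scalars.

\vspace{0.3cm}
\textbf{Structure of the paper.} In Section \ref{sec_sheaves} we recall the category $\fF$, introduce nef sheaves and exceptional thickenings, and construct families over a free algebra.

Theorem A is proved in Section \ref{sec_growth}. The later sections do not depend on it.

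In Section \ref{sec_centre} we construct the contraction, first in genus zero (see Section \ref{ssec_genus0}) and then in genus one (see Sections \ref{ssec_E}--\ref{ssec_genus1}).

In Section \ref{sec_converse} we start from a contraction, prove the converse statements and deduce Theorem C.

\vspace{0.3cm}
\textbf{Notation.}
The ground field $\kk$ is algebraically closed. Throughout, $X$ is a separated scheme of finite type over $\kk$ and $C=\bigcup_{i=1}^nC_i\subset X$ is a connected reduced closed curve with $C_i\simeq\mathbb{P}^1$. We denote by $I$ its ideal and by $\hX$ the completion of $X$ along $C$. We put $S_i=\oO_{C_i}(-1)$ and $\omega_i=\oO_{C_i}(-2)$.

A \emph{thickening} is a non-empty closed subscheme of $X$ supported on $C$. It need not contain $C$. All sheaves are coherent, and $\Coh_C(X)$ is the category of those supported on $C$. For $G\in\Coh_C(X)$, we denote by $\mult G$ the sum of the lengths of $G$ at the generic points of the $C_i$.

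\section{Sheaves on thickenings of rational curves}\label{sec_sheaves}

We relate the category $\fF$ to the thickenings of $C$. Thickenings of genus zero give objects of $\fF$, while a thickening of positive genus gives a family of such objects.

\subsection{The deformation category and its centre}

Since $\dim C=1$, the functor $H^1$ is right exact on thickenings and on $\hX$. The cohomology of a sheaf $G$ on $\hX$ is the inverse limit of the cohomology of the sheaves $G/I^jG$. A line bundle on a thickening $W$ extends to $\hX$, with any prescribed degrees on the $C_i\not\subset W$. We fix a line bundle $\oO(1)$ on $\hX$ of degree one on every $C_i$. If $V$ is a vector bundle of degree $e$ on every $C_i$, then
$$
\chi(G\otimes V)=\rk V\cdot\chi(G)+e\mult G,\qquad G\in\Coh_C(X).
$$

We call $G\in \Coh_C(X)$ \emph{semi-stable} if $\chi(G)=0$ and $\chi(G')\leq 0$ for all $G'\subset G$. Semi-stable sheaves are pure of dimension one. They form an abelian subcategory of $\Coh_C(X)$, closed under extensions, in which every object has finite length. Its simple objects are called \emph{stable}, and they remain stable under field extensions \cite[Section 1.5]{HL}. A sheaf is \emph{null} if its $H^0$ and $H^1$ vanish. Null sheaves supported on $C$ are semi-stable, and the $S_i$ are null and stable.

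Let $\fF$ be the extension closure of $\{S_i\}$. It is a Serre subcategory of the category of semi-stable sheaves, and the length of $G\in\fF$ is $\mult G$. By \cite[Theorem A and Section 4.2]{BB20}, $\fF$ ind-represents the functor of non-commutative deformations of $(S_1,\ldots,S_n)$, and its subcategory $\fF_l=\{G\,|\,\rad^lG=0\}$ has a projective generator. Hence $\fF_l$ is the category of finite dimensional modules over a basic finite dimensional algebra $A_l$. The \emph{deformation algebra} of $C$ is $A=\varprojlim A_l$. We have $A_l=A/\fr^l$.

The centre $Z$ of $A$ is the ring of endomorphisms of the identity functor of $\fF$. If $C_i$ meets $C_j$, for $i\ne j$, then $\Ext^1(S_i,S_j)\neq0$. Therefore an element of $Z$ acts on all $S_i$ by the same scalar. We denote by $\fz\subset Z$ the maximal ideal of elements for which this scalar is zero.

\begin{LEM}\label{lem_centre}
The algebra $A$ is finite over $Z$ if and only if there exist $z_1,\ldots,z_d\in\fz$ such that the objects of $\fF$ annihilated by them have bounded Loewy length. In this case $A$ is finite over $\kk[[z_1,\ldots,z_d]]$, and the least possible $d$ is the Krull dimension of $Z$.
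\end{LEM}
\begin{proof}
If $A$ is finite over $Z$, then $A/\fz A$ is finite dimensional, so $\fr^N\subset\fz A+\fr^{N+1}$ for some $N$. Finitely many elements of $\fz$ suffice for this inclusion, and a module annihilated by them is annihilated by $\fr^N$. Conversely, given $z_1,\ldots,z_d$, the algebra $A$ is finite over $\kk[[z_1,\ldots,z_d]]$ by the topological Nakayama lemma. Then $Z$ is Noetherian and local, of dimension at most $d$, and any system of parameters of $Z$ has the required property.
\end{proof}

\subsection{Nef sheaves}

We call a sheaf $M$ on $\hX$ \emph{nef} if $\Hom(M,S_i)=0$ for all $i$. Equivalently, every restriction $M|_{C_i}$ is globally generated. Nef sheaves are closed under quotients, extensions and tensor products. A stable sheaf which is not one of the $S_i$ is nef.

\begin{LEM}\label{lem_nef}
\begin{enumerate}
\item If $G\in\fF$ and $M$ is nef, then $H^1(G\otimes M)=0$.
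\item Let $X'$ be either $\hX$ or a connected one-dimensional thickening. A nef ideal $\fb\neq\oO_{X'}$ vanishes on $X'_{\rm red}$.
\end{enumerate}
\end{LEM}
\begin{proof}
(1) holds for $G=S_i$, and the functor $H^1(-\otimes M)$ is right exact. For (2), the image of $\fb$ in $\oO_{C_i}$ is either $0$ or $\oO_{C_i}$. By connectedness, the same alternative holds for all $C_i\subset X'$.
\end{proof}

\subsection{Exceptional thickenings}

\begin{DEF}
A one-dimensional thickening $W$ is \emph{exceptional} if the ideal $I_x\subset\oO_W$ of some closed point $x\in W$ lies in $\fF$.
\end{DEF}

Every $C_i$ is exceptional. An exceptional thickening has $H^0(\oO_W)=\kk$ and $H^1(\oO_W)=0$. In particular, it is connected.

\begin{LEM}\label{lem_exc}
Let $W$ be exceptional. Then $I_y\in\fF$ for every closed $y\in W$, and $\oO_W$ is pure. A nef sheaf $M$ on $W$ is globally generated and has $H^1(M)=0$.
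\end{LEM}
\begin{proof}
If $y\in C_i\subset W$, then $I_y$ is an extension of $S_i$ by the ideal of $C_i$ in $W$. Hence $I_y$ lies in $\fF$ if and only if this ideal does. The first claim follows by connectedness, and it implies purity. By Lemma \ref{lem_nef}, $H^1(I_yM)=0$ for all $y$, which gives the claims about $M$.
\end{proof}

Let $W$ be exceptional, with ideal $I_W$ in $X$, and let $\varphi\colon I_W\to S_i$ be non-zero. Its kernel defines a thickening $W'$ with an exact sequence
\begin{equation}\label{eqtn_step}
0\to\oO_{C_i}(-a)\to\oO_{W'}\to\oO_W\to0,\qquad a\geq1.
\end{equation}
If $a=1$, then $W'$ is exceptional. If $a\geq2$, then $\chi(\oO_{W'})\leq0$, so $H^1(\oO_{W'})\neq0$. Iterating this step is our analogue of the computation sequence of \cite{Lau72}, \emph{cf.} also \cite{Jim92}.

\begin{LEM}\label{lem_laufer}
Let $X'$ be a thickening.
\begin{enumerate}
\item If $H^1(\oO_{X'})=0$, then nef sheaves on $X'$ are globally generated and have no $H^1$, and semi-stable sheaves on $X'$ lie in $\fF$.
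\item If $H^1(\oO_{X'})\neq0$, then there is a sequence \eqref{eqtn_step} with $W$ exceptional, $W'\subset X'$ and $a\geq2$.
\end{enumerate}
\end{LEM}
\begin{proof}
We may assume that $X'$ is connected of dimension one. Let $W\subset X'$ be an exceptional thickening of maximal multiplicity and $\fb$ its ideal in $X'$. If $\fb$ is not nef, we get a sequence as in (2), and then $H^1(\oO_{X'})\neq0$.

If $\fb$ is nef, it is nilpotent by Lemma \ref{lem_nef}. A nef sheaf $M$ on $X'$ is then filtered by the nef sheaves $\fb^jM/\fb^{j+1}M$ on $W$. By Lemma \ref{lem_exc}, $M$ is globally generated and $H^1(M)=0$. In particular, $H^1(\oO_{X'})=0$. Moreover, $\chi(M)>0$ for $M\neq0$, so every stable sheaf on $X'$ is one of the $S_i$.
\end{proof}

\subsection{Families over a free algebra}\label{ssec_free}

Let $W$ be exceptional and assume that $\Sigma:=\Hom(I_W,\omega_i)$ is non-zero. We have an exact sequence
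$$
0\to\Sigma\to\Ext^1(\oO_W,\omega_i)\to H^1(\omega_i)=\kk .
$$
For $e\in\Ext^1(\oO_W,\omega_i)$, denote by $G_e$ the corresponding extension. It is null if and only if $e\notin\Sigma$. As $\Sigma\neq0$, there is a closed point $x\in C_i\cap W$. Let $e_0$ be the class of the extension
$$
G_{e_0}=S_i\times_{\oO_x}\oO_W .
$$
This sheaf is also an extension of $S_i$ by $I_x$. Hence $G_{e_0}\in\fF$ and $\Ext^1(\oO_W,\omega_i)=\kk e_0\oplus\Sigma$.

Take linearly independent $\sigma_1,\ldots,\sigma_p\in\Sigma$ and put $B=\kk\langle\!\langle x_1,\ldots,x_p\rangle\!\rangle$. For a finite dimensional nilpotent left $B$-module $U$, let
$$
0\to U\otimes\omega_i\to G(U)\to U\otimes\oO_W\to0
$$
be the extension with class $1\otimes e_0+\sum x_j\otimes\sigma_j$. We construct it as a push-out of the tensor product of $U$ with the universal extension of $\oO_W$ by $\omega_i$. Then $U\mapsto G(U)$ is an exact functor. As $G(\kk)=G_{e_0}$, it takes values in $\fF$.

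\begin{PROP}\label{prop_free}
\begin{enumerate}
\item For $p=1$, the Loewy lengths of the sheaves $G(\kk[x_1]/x_1^N)$ are unbounded. In particular, $A$ is infinite dimensional.
\item If $\dim\Sigma\geq2$, then $A$ is not finite over its centre.
\end{enumerate}
\end{PROP}
\begin{proof}
(1) The space $\Hom(G(U),S_j)$ is the kernel of
$$
e_0+x_1\sigma_1\colon U^*\otimes\Hom(\omega_i,S_j)\to U^*\otimes\Ext^1(\oO_W,S_j).
$$
We have $\Ext^1(\oO_W,S_j)=\Hom(I_W,S_j)$. Composition with $\sigma_1$ is injective, because $\sigma_1$ is generically surjective. So the matrix $e_0+x_1\sigma_1$ is injective over $\kk(x_1)$. By the Smith normal form, its kernel for $U=\kk[x_1]/x_1^N$ has dimension bounded independently of $N$. Thus the sheaves $G(U)$ have bounded top and unbounded length.

(2) Take $p=2$. We show that an endomorphism $z$ of the functor $G$ is a scalar. Then $\fz$ annihilates every $G(U)$, and we conclude by (1) and Lemma \ref{lem_centre}.

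The composite $U\otimes\omega_i\to G(U)\xrightarrow{z}G(U)\to U\otimes\oO_W$ is natural in $U$, so it is given by an element $\varphi\in B\otimes\Hom(\omega_i,\oO_W)$. We claim that $\varphi=0$. If $C_i\not\subset W$, this follows from the purity of $\oO_W$. Otherwise $I_W$ annihilates $G_{e_0}$, and a local section $h$ of $I_W$ acts on $G(U)$ through the map
$$
\pm\textstyle\sum x_j\otimes\sigma_j(h)\colon U\otimes\oO_W\to U\otimes\omega_i .
$$
As $h$ commutes with $z$ and annihilates $\oO_W$, the composite of this map with $\varphi$ is zero. Comparing the words that end with $x_1$, we see that every coefficient of $\varphi$ vanishes on the image of $\sigma_1$. By purity, $\varphi=0$.

Hence $z$ acts on $U\otimes\omega_i$ and on $U\otimes\oO_W$ by some $a,b\in B$, and
$$
a\big(1\otimes e_0+\textstyle\sum x_j\otimes\sigma_j\big)=\big(1\otimes e_0+\textstyle\sum x_j\otimes\sigma_j\big)b .
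$$
It follows that $a=b$ commutes with $x_1$ and $x_2$, so it is a scalar. Finally, $z-a$ factors through a map $U\otimes\oO_W\to U\otimes\omega_i$, and $H^0(\omega_i)=0$.
\end{proof}

\section{The growth of the deformation algebra}\label{sec_growth}

The dimension of $A_l$ is the multiplicity of the minimal projective generator of $\fF_l$. We bound it from above by building this sheaf out of global sections. For the lower bound, we show that slow growth makes the generator close to a vector bundle of degree zero.

\subsection{Polynomial growth for semi-definite curves}

\begin{PROP}\label{prop_upper}
Let $C\subset X$ be semi-definite and $m_l=\mult\oO_X/I^l$. Then $\dim A_l\leq n\,l\,m_l^2$.
\end{PROP}
\begin{proof}
It suffices to show that $\mult G\leq l\,m_l^2$ for $G\in\fF_l$ with simple top $S_i$. Such a sheaf is annihilated by $I^l$. By Lemma \ref{lem_nef}, the surjection $\oO(-1)\to S_i$ lifts to a map $\oO(-1)\to G$. Let $G_0$ be its image. Then $G/G_0$ is nef. Define $G_{j+1}\supset G_j$ by letting $G_{j+1}/G_j$ be the subsheaf of $G/G_j$ generated by global sections.

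A globally generated sheaf is filtered by structure sheaves of thickenings, so its Euler characteristic is non-negative. Also $G_0\simeq\oO_W(-1)$ for a thickening $W$. Hence $\chi(G_j)\geq\chi(G_0)\geq-m_l$. As $G$ is null,
$$
h^0(G/G_j)=h^1(G_j)=-\chi(G_j)\leq m_l .
$$
Therefore $\mult G_{j+1}/G_j\leq m_l^2$.

It remains to show that $G_{l-1}=G$. We prove by induction that $G=G_j+\rad^{j+1}G$. This holds for $j=0$. If it holds for $j$, then $Q=G/(G_j+\rad^{j+2}G)$ is a quotient of a direct sum of the sheaves $S_1,\ldots,S_n$. So the quotient of $Q$ by its maximal subsheaf of finite length is a direct sum of vector bundles on the components of $C$. These bundles are nef, because $G/G_0$ is. Hence $Q$ is globally generated. The kernel of $G/G_j\to Q$ is a quotient of $\rad^{j+2}G$, so it has no $H^1$ and the sections of $Q$ lift to $G/G_j$. Thus $G_{j+1}$ maps onto $Q$.
\end{proof}

\subsection{Exponential growth for all other curves}

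In the next two lemmas we assume that $X$ is supported on $C$ and put $m=\mult\oO_X$. For a sheaf $G$, let $\delta(G)=\sum_i\dim\Hom(G,S_i)$.

\begin{LEM}\label{lem_hecke}
Every sheaf $G$ on $X$ is a subsheaf of a nef sheaf $G^+$ such that $G^+/G$ has length at most $m\delta(G)$.
\end{LEM}
\begin{proof}
Let $\varphi\colon G\to S_i$ be non-zero. Choose a general point $x\in C_i$, a function $t\in\oO_{X,x}$ which restricts to a local parameter on $C_i$, and $v\in G_x$ such that $\varphi(v)$ generates $S_i$ at $x$. Then $t$ is a non-zero divisor on $\oO_{X,x}$ and on $G_x$. Enlarge $G$ at $x$ by the element $t^{-1}v$. The resulting sheaf $G'$ contains $G$ with colength at most $m$. The restriction $\Hom(G',S_j)\to\Hom(G,S_j)$ is injective for all $j$, and $\varphi$ does not extend to $G'$. So $\delta(G')<\delta(G)$, and we conclude by induction.
\end{proof}

\begin{LEM}\label{lem_cover}
Let $G$ be a nef sheaf on $X$ and $r=\max_ih^0(G|_{C_i})$. Then $G$ is a quotient of a vector bundle $V$ of rank $r$ which is trivial on every $C_i$.
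\end{LEM}
\begin{proof}
Choose surjections $u_i\colon\oO_{C_i}^r\to G|_{C_i}$. Over a dense open set $U\subset X$ that misses the singular points of $C$, they lift to a surjection $u\colon\oO_U^r\to G|_U$. For each of the finitely many $x\notin U$, choose a surjection $v_x\colon\oO_{X,x}^r\to G_x$.

Two surjections from a free module of finite rank onto a module over a local ring differ by an automorphism. So, for $C_i\ni x$, there is $g\in\mathrm{GL}_r(\oO_{C_i,x})$ with $u_ig=v_x|_{C_i}$. At the generic point of $C_i$ we have $IG=u(I\oO_X^r)$. Hence $g$ lifts there to an invertible matrix $\tilde g$ over $\oO_X$ with $u\tilde g=v_x$. We use the matrices $\tilde g$ to glue $\oO_U^r$ with trivial bundles on small neighbourhoods of the points $x$. The resulting bundle maps onto $G$. It is trivial on $C_i$, because each $g$ is invertible at $x$.
\end{proof}

\begin{PROP}\label{prop_lower}
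If $C\subset X$ is not semi-definite, then there is $c>1$ such that $\dim A_l\geq c^l$ for all large $l$.
\end{PROP}
\begin{proof}
Replacing $X$ by a closed subscheme that contains $C$ does not increase $\dim A_l$. So we may assume that $X$ is supported on $C$ and contains a subscheme $W$ with $\chi(\oO_W)<0$. Put
$$
\mu=\inf\{\chi(M)/\mult M\,|\,M\text{ is a nef sheaf on }X,\ \mult M>0\}.
$$
As $\oO_W$ is nef, $\mu<0$. Also $\mu>-\infty$. Indeed, fix a filtration of $\oO_X$ by ideals whose factors are line bundles on the $C_i$ or sheaves of finite length. It induces a filtration of $M$ whose one-dimensional factors are quotients of twists of the globally generated sheaves $M|_{C_i}$ by these line bundles. By Lemma \ref{lem_hecke}, every sheaf $N$ on $X$ satisfies
\begin{equation}\label{eqtn_mu}
\chi(N)\geq\mu\mult N-m\delta(N).
\end{equation}

Put $a_l=\dim A_l$. Since $H^1(\oO_X)\neq0$, Lemma \ref{lem_laufer} and Proposition \ref{prop_free} give $a_l\to\infty$. Assume that the proposition fails. Then $(a_{l+1}-a_l)/a_l\to0$ along a sequence of values of $l$, to which we restrict.

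Let $P\in\fF_l$ correspond to the free $A_l$-module of rank one. Then $\mult P=a_l$, $\delta(P)=n$ and $\sum_i\dim\Ext^1(P,S_i)=a_{l+1}-a_l$. Let $G=P^+$ be as in Lemma \ref{lem_hecke}. As $\dim\Ext^1(\oO_x,S_i)\leq1$ for a point $x$, we get
$$
e:=\textstyle\sum_i\dim\Ext^1(G,S_i)=o(a_l).
$$
Put $r_i=\rk G|_{C_i}$ and $r=\max_ih^0(G|_{C_i})$. The space $\Ext^1_{C_i}(G|_{C_i},S_i)$ has dimension $h^0(G|_{C_i})-r_i$ and embeds into $\Ext^1(G,S_i)$. So $h^0(G|_{C_i})\leq r_i+e$. If $x\in C_i\cap C_j$, then $r_j\leq\dim G\otimes\oO_x\leq r_i+e$. Since $C$ is connected, $r_i\geq r-ne$ for all $i$. On the other hand, $a_l=\mult G\leq mr$. Hence $e=o(r)$, and $r_i\geq r/2$ for large $l$.

By Lemma \ref{lem_cover}, there is an exact sequence $0\to N\to V\to G\to0$ with $V$ of rank $r$ and trivial on every $C_i$. As $\Ext^\bullet(V,S_i)=0$, we have $\delta(N)=e$. Let $M$ be nef with $\mult M>0$, and let $N'$ be the image of $N\otimes M$ in $V\otimes M$. The dual of $M|_{C_i}$ embeds into a trivial bundle of the same rank, so
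$$
\delta(N')\leq\delta(N\otimes M)\leq e\mult M .
$$
Further, $\mult(G\otimes M)\geq\sum r_i\rk M|_{C_i}\geq\frac{r}{2m}\mult M$. Hence
$$
\mult N'\leq r\Big(1-\frac1{2m}\Big)\mult M .
$$
By Lemma \ref{lem_nef}, $H^1(P\otimes M)=0$, so $H^1(G\otimes M)=0$. Thus $r\chi(M)=\chi(V\otimes M)\geq\chi(N')$. Applying \eqref{eqtn_mu} to $N'$, we obtain
$$
\frac{\chi(M)}{\mult M}\geq\mu\Big(1-\frac1{2m}\Big)-\frac{me}{r}.
$$
Letting $l\to\infty$ and taking the infimum over $M$ gives $\mu\geq\mu(1-\frac1{2m})$. This contradicts $-\infty<\mu<0$.
\end{proof}

Since $m_l=O(l^{\,\dim X-1})$, Propositions \ref{prop_upper} and \ref{prop_lower} imply

\begin{THM}\label{thm_growth}
If $C\subset X$ is semi-definite, then $\dim A/\fr^l=O(l^{\,2\dim X-1})$. Otherwise, there is $c>1$ such that $\dim A/\fr^l\geq c^l$ for all large $l$.
\end{THM}

\section{The centre as a source of functions}\label{sec_centre}

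We turn central elements of $A$ into functions on $\hX$. The construction depends on whether $H^1(\hX,\oO)$ vanishes. Except for Section \ref{ssec_contr}, we assume in this section that $A$ is finite over its centre, and we fix $z_1,\ldots,z_d\in\fz$ as in Lemma \ref{lem_centre}, with $d=\dim Z$.

\subsection{Contractions}\label{ssec_contr}

Put $R=H^0(\hX,\oO)$ and let $\fm\subset R$ be the ideal of functions that vanish on $C$.

\begin{LEM}\label{lem_alg}
If $\fm\oO_{\hX}$ contains a power of $I$, then $C$ is a fibre of a contraction $f\colon Y\to\Spec R$. It is acyclic if and only if $H^1(\hX,\oO)=0$.
\end{LEM}
\begin{proof}
The ideal $\fm\oO_{\hX}$ is generated by finitely many $u_1,\ldots,u_q\in\fm$. They define a proper adic morphism $\hX\to\Spf\kk[[u_1,\ldots,u_q]]$, and $\oO(1)$ is ample on its closed fibre. By Grothendieck's algebraization theorem \cite[5.4.5]{EGA}, $\hX$ is the completion of a projective scheme $Y$ over $\kk[[u_1,\ldots,u_q]]$. The theorem on formal functions gives $H^j(Y,\oO)=H^j(\hX,\oO)$. So $R$ is finite over $\kk[[u_1,\ldots,u_q]]$. It is local, because $C$ is connected.
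\end{proof}

\subsection{The case of genus zero}\label{ssec_genus0}

\begin{PROP}\label{prop_genus0}
If $H^1(\hX,\oO)=0$, then $\fm\oO_{\hX}$ contains a power of $I$.
\end{PROP}
\begin{proof}
First, we bound the multiplicity of an exceptional thickening $W\supset C_1$. Fix two distinct points $x,y\in C_1$. Their ideals $I_x,I_y\subset\oO_W$ and the ideal $\mathfrak p\subset\oO_W$ of $C_1$ lie in $\fF$. An element $z\in\fz$ acts on $I_x$, away from $x$, as multiplication by a function $z_x$ on $W\setminus\{x\}$. Similarly, we get $z_y$. Both are sections of $\mathfrak p$, because $z$ annihilates $I_x/\mathfrak p\simeq I_y/\mathfrak p\simeq S_1$. Both induce the action of $z$ on $\mathfrak p$, so $(z_x-z_y)\mathfrak p=0$ on $W\setminus\{x,y\}$. Hence
$$
z_x^2=z_xz_y=z_y^2 .
$$
Thus $z_x^2$ and $z_y^2$ glue to an element of $H^0(\mathfrak p)=0$. By purity, $z^2$ annihilates $I_x$.

It follows that $I_x$ is a module over the finite dimensional algebra $A/(z_1^2,\ldots,z_d^2)$. Its top is bounded independently of $W$, since $I_x$ is a quotient of the ideal of $x$ in $X$. So $\mult\oO_W$ is bounded.

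Now take an exceptional $W\supset C_1$ of maximal multiplicity, with ideal $\fa\subset\oO_{\hX}$. A sequence \eqref{eqtn_step} with $a=1$ contradicts maximality, and one with $a\geq2$ contradicts $H^1(\hX,\oO)=0$. Hence $\fa$ is nef, and $W\supset C$ by Lemma \ref{lem_nef}. By Lemma \ref{lem_exc}, the sheaves $\fa^j/\fa^{j+1}$ are globally generated and have no $H^1$. So the sections of $\fa/\fa^2$ lift to $\fa$, and $\fa\subset\fm\oO_{\hX}$.
\end{proof}

\subsection{A thickening of genus one}\label{ssec_E}

From now until Proposition \ref{prop_genus1} we assume that $H^1(\hX,\oO)\neq0$. Let $E$ be a minimal thickening with $H^1(\oO_E)\neq0$. By Lemma \ref{lem_laufer} and minimality, there is a sequence \eqref{eqtn_step} with $W'=E$ and $a\geq2$. In the notation of Section \ref{ssec_free}, $\dim\Sigma\geq a-1$. So Proposition \ref{prop_free} gives $a=2$ and $\Sigma=\kk\sigma$, where $\sigma$ is the class of
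$$
0\to\omega_i\to\oO_E\to\oO_W\to0 .
$$
In particular, $E$ is Cohen--Macaulay and $h^0(\oO_E)=h^1(\oO_E)=1$. Every non-empty proper closed subscheme of $E$ has $H^1(\oO)=0$, hence $\chi(\oO)>0$. Thus $\oO_E$ is stable. For the same reason, a non-zero map $\oO_E\to\omega_E$ is injective. As both sheaves have the same multiplicity and Euler characteristic,
$$
\omega_E\simeq\oO_E .
$$
So $H^1(G)^*=\Hom(G,\oO_E)$ for every sheaf $G$ on $E$. The functor $G^\vee=\mathcal{H}om(G,\oO_E)$ is a duality on pure one-dimensional sheaves, which changes the sign of $\chi$ and preserves stability. We denote by $\Pic^0E$ the group of line bundles of degree zero on every component of $E$. They are stable.

\begin{LEM}\label{lem_onto}
A non-zero map from a nef sheaf to $L\in\Pic^0E$ is surjective.
\end{LEM}
\begin{proof}
The image is $\fb L$ for a nef ideal $\fb\neq0$. If $\fb\neq\oO_E$, then $\fb$ is nilpotent by Lemma \ref{lem_nef}. The $\fb^j/\fb^{j+1}$ are nef sheaves on a proper subscheme of $E$, so they have no $H^1$ by Lemma \ref{lem_laufer}. This contradicts $H^1(\oO_E)\neq0$.
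\end{proof}

The non-split extensions $G_e$ of $\oO_W$ by $\omega_i$ are parametrised by the projective line through $e_0$ and $\sigma$. They are all sheaves on $E$, because $G_{e_0}$ and $G_\sigma=\oO_E$ are. They form a flat family
\begin{equation}\label{eqtn_pencil}
0\to\omega_i\boxtimes\oO_{\mathbb P^1}(1)\to\gG\to\oO_W\boxtimes\oO_{\mathbb P^1}\to0
\end{equation}
on $E\times\mathbb P^1$. Since $G_\sigma$ is a line bundle, so is the general member.

\begin{LEM}\label{lem_pencil}
For $e\neq0$, the sheaf $G_e$ lies either in $\fF$ or in $\Pic^0E$.
\end{LEM}
\begin{proof}
Non-zero subsheaves of $\omega_i$ have $\chi\leq-1$, and proper subsheaves of $\oO_W$ have $\chi\leq0$. As the extension does not split, $G_e$ is semi-stable. If $G_e\notin\fF$, it has a stable factor $Q$ which is none of the $S_j$. Then $Q$ and $Q^\vee$ are nef. By Lemma \ref{lem_onto}, the evaluation $Q\otimes Q^\vee\to\oO_E$ is surjective, so $Q$ locally has a non-zero free direct summand. Since $Q$ is pure and $\mult Q\leq\mult G_e=\mult\oO_E$, the sheaf $Q=G_e$ is a line bundle. It lies in $\Pic^0E$, because it is nef together with its dual.
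\end{proof}

\begin{LEM}\label{lem_chi}
A nef sheaf $M$ on $E$ has $\chi(M)\geq0$. If moreover $M\neq0$ and $\Hom(M,L)=0$ for all $L\in\Pic^0E$, then $\chi(M)>0$.
\end{LEM}
\begin{proof}
Let $\pi\colon E\times\mathbb P^1\to\mathbb P^1$ be the projection. The fibre of $R^1\pi_*(M\otimes\gG)$ at $e$ is $H^1(M\otimes G_e)$. It vanishes when $G_e\in\fF$, by Lemma \ref{lem_nef}. So it vanishes at $e_0$, hence at a general $e$. For such $e$ we get $\chi(M)=\chi(M\otimes G_e)\geq0$.

Assume now that $M$ has no non-zero maps to line bundles in $\Pic^0E$ and that $\chi(M)=0$. By Lemma \ref{lem_pencil} and duality, $R^1\pi_*(M\otimes\gG)=0$. Hence $\pi_*(M\otimes\gG)$ is a torsion sheaf. Let $\nN$ be the kernel of $M\otimes\gG\to M|_W\boxtimes\oO_{\mathbb P^1}$. Then the connecting map
$$
H^0(M|_W)\otimes\oO_{\mathbb P^1}\to R^1\pi_*\nN
$$
is an isomorphism. By \eqref{eqtn_pencil}, its target is a quotient of $H^1(M\otimes\omega_i)\otimes\oO_{\mathbb P^1}(1)$. So $H^0(M|_W)=0$, and $M|_W=0$ by Lemma \ref{lem_exc}. Then $M$ is a quotient of $M\otimes\omega_i$, so it is a nef sheaf on $C_i$ with $\chi=0$. Hence $M=0$.
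\end{proof}

\subsection{The action of the centre on a generic line bundle}

Put $\KK=\kk((s))$. A \emph{model} of a sheaf on $X_\KK$ is an extension of it to a sheaf $\mathcal H$ on $X_{\kk[[s]]}$ which is flat over $\kk[[s]]$, is annihilated by a power of $I$, and has $\mathcal H/s\mathcal H\in\fF$. Let $\fF_\KK$ be the full subcategory of sheaves on $X_\KK$ that admit a model. The groups $\Hom$ and $\Ext^1$ between generic fibres are obtained from those between models by inverting $s$. In particular, $\fF_\KK$ is closed under extensions.

For a model $\mathcal H$, the sheaves $\mathcal H/s^N\mathcal H$ on $X$ lie in $\fF$. So $Z$ acts on them, compatibly with $s$ and with the transition maps. By Grothendieck's existence theorem \cite[5.1.4]{EGA}, $Z$ acts on $\mathcal H$, naturally in $\mathcal H$. We obtain an action of $Z\otimes_\kk\KK$ on the identity functor of $\fF_\KK$.

The family $G_{e_0+s\sigma}$ is a model of a line bundle on $E_\KK$ of degree zero on every component. We extend this line bundle to a line bundle $\lL$ on the completion of $X_\KK$ along $C_\KK$, of degree zero on every $C_j$. The ring $Z$ acts on $\lL|_E$ by a character $\theta\colon Z\to\KK$. We have
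$$
\theta(\fz)\neq0 .
$$
Indeed, otherwise $\fz$ would annihilate the sheaves $G(\kk[s]/s^N)$, contrary to Proposition \ref{prop_free}.(1).

\begin{PROP}\label{prop_ideal_nef}
We have $\Ext^1(L,S_j)=0$ for all $j$ and all $L\in\Pic^0E$. The ideal $\fa\subset\oO_{\hX}$ of $E$ is nef, and $E\supset C$.
\end{PROP}
\begin{proof}
Twisting by line bundles of degree zero preserves the $S_j$. Hence the spaces $\Ext^1(L,S_j)$ and $\Ext^1(\lL|_E,S_j\otimes\KK)$ have the same dimension over $\kk$ and $\KK$ respectively. An extension of $\lL|_E$ by $S_j\otimes\KK$ lies in $\fF_\KK$. It is split by any $z\in\fz$ with $\theta(z)\neq0$. This proves the first claim. It gives $\Hom(\fa,S_j)=\Ext^1(\oO_E,S_j)=0$, and Lemma \ref{lem_nef} implies that $E\supset C$.
\end{proof}

Let $\mM$ be the extension closure of $\Pic^0E$ in $\Coh_C(X)$. It is a Serre subcategory of the category of semi-stable sheaves. For $L\in\Pic^0E$, the family $G_{e_0+s\sigma}\otimes L$ is a model of $\lL\otimes L$. Hence $\lL\otimes G\in\fF_\KK$ for every $G\in\mM$. Let $\fn\subset Z\otimes_\kk\KK$ be the ideal generated by the $z_j-\theta(z_j)$, and let $a_1,\ldots,a_g$ generate $A$ as a module over $\kk[[z_1,\ldots,z_d]]$.

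\begin{LEM}\label{lem_bound}
If $G\in\mM$ has simple top and $\fn^l$ annihilates $\lL\otimes G$, then $\mult G\leq g\,l^d$.
\end{LEM}
\begin{proof}
Let $\mathcal H$ be a model of $\lL\otimes G$ and $V$ the inverse limit of the $A$-modules that correspond to $\mathcal H/s^N\mathcal H$. It is a free $\kk[[s]]$-module of rank $\mult G$. By the existence theorem, an $A\otimes\kk[[s]]$-submodule $V'\subset V$ with torsion-free quotient defines a subsheaf of $\mathcal H$. Its generic fibre has $\chi=0$ and multiplicity $\rk V'$.

The $\kk[[s]]$-subalgebra of $\End V$ generated by the $z_j$ is closed in the $s$-adic topology, so it contains the image of $\kk[[z_1,\ldots,z_d]]$. Its rank is at most $l^d$, because $\fn^l$ acts by zero. Hence every element of $V$ lies in a submodule $V'$ as above of rank at most $g\,l^d$. So $\lL\otimes G$ is a sum of semi-stable subsheaves of multiplicity at most $g\,l^d$. It has simple top in the category of semi-stable sheaves on $X_\KK$, hence it equals one of them.
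\end{proof}

\subsection{The case of genus one}\label{ssec_genus1}

We call a sheaf $M$ on $\hX$ \emph{positive} if it is nef and $\Hom(M,L)=0$ for all $L\in\Pic^0E$. Positive sheaves are closed under finite direct sums and quotients.

\begin{LEM}\label{lem_positive}
Let $M$ be positive. Then $M\otimes N$ is positive for every nef $N$. We have $H^1(\hX,M)=0$, and $H^0(\hX,M)\neq0$ unless $M=0$.
\end{LEM}
\begin{proof}
A non-zero map $M\otimes N\to L$ gives a non-zero map $M\to N'^\vee$, where $N'=N|_E\otimes L^{-1}$. Its image $Q$ is positive, so $\chi(Q)>0$ by Lemma \ref{lem_chi}. But $N'\to Q^\vee$ is generically surjective, so $Q^\vee$ is nef and $\chi(Q)=-\chi(Q^\vee)\leq0$. This contradiction proves the first claim.

By Proposition \ref{prop_ideal_nef} and the first claim, the $\fa^jM/\fa^{j+1}M$ are positive sheaves on $E$. By duality they have no $H^1$. Hence $H^1(\hX,M)=0$, and the sections of $M/\fa M$ lift to $M$. If $M\neq0$, there is a non-zero such section by Lemma \ref{lem_chi}.
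\end{proof}

Let $\mathscr J$ be the set of ideals $J'\subset\fa$ with $\oO_{\hX}/J'\in\mM$. Each of them contains a power of $\fa$.

\begin{LEM}\label{lem_J}
The set $\mathscr J$ is directed downwards. There is a positive ideal $J$, contained in all its members, such that for every $N$ we have $J+\fa^N=J'+\fa^N$ for all sufficiently small $J'\in\mathscr J$.
\end{LEM}
\begin{proof}
Every $J'\in\mathscr J$ is nef, since $\Hom(J',S_j)=\Ext^1(\oO/J',S_j)$ vanishes by Proposition \ref{prop_ideal_nef}. By Lemma \ref{lem_onto}, the kernel of any map from $J'$ to $L\in\Pic^0E$ is again in $\mathscr J$. Applying this successively to the factors of $\oO/J''$, for $J''\in\mathscr J$, we find a member of $\mathscr J$ inside $J'\cap J''$.

A nef sheaf in $\Coh_C(X)$ has $\chi\geq0$, by Lemma \ref{lem_chi} applied to its $\fa$-adic filtration. So a descending chain of nef subsheaves of $\oO/\fa^N$ stabilises: first the multiplicity becomes constant, and then the Euler characteristic. Let $J_N\subset\oO/\fa^N$ be the smallest image of a member of $\mathscr J$. The maps $J_{N+1}\to J_N$ are surjective. Hence there is an ideal $J\subset\oO_{\hX}$ with image $J_N$ for all $N$. It is contained in every member of $\mathscr J$.

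Let $\varphi\colon J\to Q$ be a map, where $Q$ is one of the $S_j$ or lies in $\Pic^0E$. By the Artin--Rees lemma, $\varphi$ factors through some $J_N$, so it extends to a map $\varphi'\colon J'\to Q$ with $J'\in\mathscr J$. If $Q=S_j$, then $\varphi'=0$. If $Q\in\Pic^0E$, then $\ker\varphi'\in\mathscr J$ contains $J$. In both cases $\varphi=0$.
\end{proof}

\begin{PROP}\label{prop_genus1}
If $H^1(\hX,\oO)\neq0$, then $\fm\oO_{\hX}$ contains a power of $I$. Moreover, $\oO/(J+\fm\oO)$ lies in $\mM$, and $\fn$ annihilates its twist by $\lL$.
\end{PROP}
\begin{proof}
First, we work modulo $J$. By Lemmas \ref{lem_positive} and \ref{lem_J}, the ring $R$ maps onto
$$
H^0(\oO/J)=\varprojlim_{J'\in\mathscr J}H^0(\oO/J').
$$
An element $z\in Z$ acts on $\lL\otimes\oO/J'$ as multiplication by an element of $H^0(\oO/J')\otimes\KK$, and these elements are compatible as $J'$ varies. Since the spaces $H^0(\oO/J')$ are finite dimensional, each of these elements lies in the image of $R\otimes\KK$. Its restriction to $E$ is $\theta(z)$. Hence $\fn$ annihilates $\lL\otimes\oO/(J'+\fm\oO)$.

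The sheaf $\oO/(J'+\fm\oO)$ is the cokernel of a map from a finite direct sum of copies of $\oO/J'$ to $\oO/J'$, so it lies in $\mM$. Its top is $\oO_E$, because $\oO_E$ is the only member of $\Pic^0E$ with a section, and $h^0(\oO_E)=1$. By Lemma \ref{lem_bound}, its multiplicity is at most $g$. So the ideal $J'+\fm\oO$ does not depend on $J'$ once $J'$ is small. By Lemma \ref{lem_J}, it is then contained in $J+\fm\oO+\fa^N$ for all $N$, hence it equals $J+\fm\oO$. This proves the second claim, and shows that $J+\fm\oO$ contains a power of $I$.

It remains to show that $\fm\oO$ contains a power of $J$. Let $\bigoplus\fb_N$ be the ideal of the Rees algebra $\bigoplus_{N\geq0}J^N$ generated by the global sections of positive degree. By the Noetherian property, it is generated by finitely many of them. For $N$ larger than their degrees, $\fb_N$ is a quotient of a finite direct sum of sheaves $J^{j}$ with $j\geq1$. So $\fb_N$ is positive and $H^1(\fb_N)=0$, by Lemma \ref{lem_positive}. The map $H^0(J^N)\to H^0(J^N/\fb_N)$ is therefore surjective, and it is zero by the definition of $\fb_N$. Thus the positive sheaf $J^N/\fb_N$ has no sections, so it vanishes. Hence $J^N=\fb_N\subset\fm\oO$.
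\end{proof}

Lemma \ref{lem_alg} and Propositions \ref{prop_genus0}, \ref{prop_ideal_nef} and \ref{prop_genus1} imply

\begin{THM}\label{thm_contraction}
Assume that $A$ is finite over its centre. Then $C$ is a fibre of a contraction. If the contraction is not acyclic, then there is a Gorenstein thickening $E\supset C$ with $H^0(\oO_E)=\kk$, $\omega_E\simeq\oO_E$ and nef ideal.
\end{THM}

\section{The deformation algebra of a fibre}\label{sec_converse}

Let now $f\colon Y\to\Spec R$ be a contraction with fibre $C$. We identify $\Coh_C(X)$ with $\Coh_C(Y)$, and sheaves on $\hX$ with sheaves on $Y$. Multiplication by functions gives a homomorphism $R\to Z$. We show that $A$ is finite over $R$ if $f$ is acyclic. For flat fibrations of genus one, one more central element is needed.

\subsection{Acyclic contractions}

Let $\Delta\subset\Spec R$ be the closed set over which the fibres of $f$ have dimension one. For normal varieties the next proposition is essentially contained in \cite{DW19} and \cite{BB22}. We include the proof in our generality. It uses the vector bundle of M.~Van den Bergh \cite{VdB}.

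\begin{PROP}\label{prop_acyclic}
If $f$ is acyclic, then $A$ is finite over $R$ and $\dim Z=\dim\Delta$.
\end{PROP}
\begin{proof}
Generators of the $R$-module $H^1(Y,\oO(-1))$ define an extension
$$
0\to\oO(-1)\to\nN\to\oO^r\to0
$$
with $H^1(\nN)=0$. Let $\pP$ be the quotient of $\nN$ by the subsheaf generated by global sections. This subsheaf has no $H^1$, so $\pP$ is null. For $G\in\fF$, we have $\Hom(\pP,G)=\Hom(\oO(-1),G)$, and $G(1)$ is globally generated. So $G$ is a quotient of a direct sum of copies of $\pP$.

The support of $\pP$ maps onto $\Delta$. Indeed, a null sheaf vanishes where $f$ is finite, while $\nN$ has negative degree on every curve in a fibre, so it is not globally generated along such a curve.

Take $u=(u_1,\ldots,u_q)$ in $\fm$. The cokernel of a map between null sheaves is null, so $\pP/u\pP$ is null. If $V(u)\cap\Delta=\{\fm\}$, this sheaf is supported on $C$ and lies in $\fF$ by Lemma \ref{lem_laufer}. Its Loewy length bounds that of all objects of $\fF$ annihilated by $u$. By Lemma \ref{lem_centre}, $A$ is finite over $R$ and $\dim Z\leq\dim\Delta$.

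Conversely, $Z$ is finite over $R$, so we can choose $u$ with $q=\dim Z$ such that the objects annihilated by $u$ lie in some $\fF_l$. Then $I^l$ annihilates $\pP/(u,\fm^N)\pP$ for all $N$. Hence $\pP/u\pP$ is supported on $C$. So $V(u)\cap\Delta=\{\fm\}$ and $\dim\Delta\leq q$.
\end{proof}

\begin{COR}\label{cor_finite}
The algebra $A$ is finite dimensional if and only if $C$ is a fibre of an acyclic contraction which is an isomorphism outside $C$.
\end{COR}
\begin{proof}
If $A$ is finite dimensional, then $H^1(\hX,\oO)=0$ by Lemma \ref{lem_laufer} and Proposition \ref{prop_free}.(1). The statement now follows from Theorem \ref{thm_contraction} and Proposition \ref{prop_acyclic}, as $f$ is an isomorphism over the complement of $\Delta$.
\end{proof}

\subsection{Flat fibrations of genus one}

The extra central element plays the role of the Weierstrass function on the relative Jacobian. We construct it from the spherical twist \cite{ST} by $\oO_Y$.

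\begin{PROP}\label{prop_flat}
Let $f$ be flat and $R$ normal. Assume that the closed fibre $F$ is Gorenstein with $H^0(\oO_F)=\kk$ and $\omega_F\simeq\oO_F$, that the generic fibre is smooth, and that the fibre over every prime of height one has a smooth point. Then $A$ is finite over its centre.
\end{PROP}
\begin{proof}
By cohomology and base change, $R\Gamma(\oO_Y)\simeq R\oplus R[-1]$ and $\omega_{Y/R}\simeq\oO_Y$. We identify Fourier--Mukai functors with their kernels on $Y^2=Y\times_RY$, and denote by $D\subset Y^2$ the diagonal. Let $T$ be the cone of $\oO_{Y^2}\to\oO_D$. Then $T\oO_Y\simeq\oO_Y$. So we have exact triangles
$$
\oO_{Y^2}\to T^{j-1}\xrightarrow{\,c\,}T^j\xrightarrow{\,\rho\,}\oO_{Y^2}[1],
$$
and $Rp_*T^j\simeq\oO_Y$ for either projection $p$. Since $\oO_{Y^2}[1]\simeq p^!\oO_Y$, we have $\Ext^i(\oO_D,\oO_{Y^2}[1])\simeq H^i(\oO_Y)$. Let $\tau$ be a generator for $i=0$. Then $Rp_*\tau$ is a split monomorphism. With $N^i_j=\Ext^i(\oO_D,T^j)$, we get exact sequences
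$$
0\to N^0_{j-1}\to N^0_j\to R\xrightarrow{\partial_j}N^1_{j-1}\to N^1_j\to H^1(\oO_Y).
$$

We claim that $\partial_2=0$. There is an exact sequence $0\to H^1(\oO_Y)\to N^1_0\to\Der_R(\oO_Y)$. The image $v$ of $\partial_1(1)$ is a vector field without zeros on the smooth locus of $f$, because there $\tau$ is the class of the extension $\oO(D)$ of $\oO_D$ by $\oO$. Any other derivation is $hv$, for some $h$ in the fraction field of $R$. By our assumptions $h$ is regular in codimension one, so $h\in R$. Hence the cokernel of $\partial_1$ is $H^1(\oO_Y)$, and $N^1_1$ is torsion-free. It thus suffices to check the claim on the geometric generic fibre. There the Fourier--Mukai transform turns $T$ into tensoring with a line bundle $L$ of degree one on the Jacobian \cite{ST}, and $N^0_j$ becomes $H^0(L^j)$. The claim follows from $h^0(L^2)>h^0(L)$.

So there is $x\colon\mathrm{Id}\to T^2$ with $\rho x=\tau$. Then $Rp_*x$ is a split monomorphism $\oO_Y\to\oO_Y$, hence an isomorphism. It follows that $R\Gamma(x_G)$ is an isomorphism for every $G$. On $\fF$ the transformation $c^2$ is invertible, and $z=(c^2)^{-1}x$ is an element of $Z$. Subtracting a scalar multiple of $c^2$ from $x$, we may assume that $z\in\fz$.

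The cone of $x$ on the sheaf $\oO_F(-1)$ lies in non-positive degrees and has no cohomology on $Y$. As it is supported on a curve, its cohomology sheaf $Q$ in degree zero is null. Let $G\in\fF$ be annihilated by $\fm$ and $z$. For $u\colon\oO_F(-1)\to G$ we have $T^2(u)\circ x=x_G\circ u=0$. So $T^2(u)$, and with it $u=(c^2)^{-1}\circ T^2(u)\circ c^2$, factors through $Q$. Hence $G$ is a quotient of a direct sum of copies of the semi-stable sheaf $Q$, and its Loewy length is at most $\mult Q$. We conclude by Lemma \ref{lem_centre}.
\end{proof}

\subsection{Curves on smooth varieties}

\begin{LEM}\label{lem_dim}
Assume that $A$ is finite over its centre, that $Y$ is integral and that the generic fibre of $f$ is a curve of genus one. Then $\dim Z\geq\dim Y$.
\end{LEM}
\begin{proof}
We use the notation of Sections \ref{ssec_E}--\ref{ssec_genus1}. A non-zero ideal on the generic fibre has non-zero $H^1$, while $H^1(Y,J)=0$. So $J=0$. As in Proposition \ref{prop_genus1}, all the sheaves $\oO/\fm^l\oO$ lie in $\mM$. By that proposition, $\fn$ annihilates the twist by $\lL$ of $\oO/\fm\oO$, hence that of every $\fm^j\oO/\fm^{j+1}\oO$.

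We construct vector bundles $U_l$ on $\hX$, filtered by $l$ copies of $\oO$, with $\Hom(U_l,\oO_E)=\kk$. Put $U_1=\oO$. Given $U_l$, we have $H^1(U_l^\vee|_E)=\kk$. We lift a generator to $\Ext^1(U_l,\oO)$ and let $U_{l+1}$ be the corresponding extension.

The sheaf $G=U_l\otimes\oO/\fm^l\oO$ lies in $\mM$ and has top $\oO_E$. The product of the filtrations on the two factors has fewer than $2l$ steps, and its graded pieces are direct sums of sheaves $\fm^j\oO/\fm^{j+1}\oO$. So $\fn^{2l}$ annihilates $\lL\otimes G$, and $\mult G\leq g(2l)^d$ by Lemma \ref{lem_bound}. On the other hand, $\mult G=l\cdot\mult\oO/\fm^l\oO$ grows like $l^{\dim Y}$. Hence $d\geq\dim Y$.
\end{proof}

We use the following form of the Kawamata--Viehweg vanishing theorem, due to T.~Murayama \cite[Theorem A]{Mur}. Let $f$ be a proper surjective morphism of integral Noetherian $\mathbb Q$-schemes, whose source $Y$ is regular and whose target has a dualizing complex. If a Cartier divisor $M$ is $f$-nef and $f$-big, then $R^jf_*\oO(K_Y+M)=0$ for $j>0$.

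\begin{THM}\label{thm_smooth}
Let $X$ be a smooth variety over a field $\kk$ of characteristic zero, with $K_X\cdot C_i\leq0$ for all $i$.
\begin{enumerate}
\item $C$ is a fibre of a birational contraction if and only if $A$ is finite over $Z$ and $\dim Z\leq\dim X-2$. The exceptional locus then has dimension $\dim Z+1$.
\item $C$ is a fibre of a contraction whose generic fibre is a curve of genus zero if and only if $A$ is finite over $Z$ and $\dim Z=\dim X-1$.
\item If $A$ is finite over $Z$ and $\dim Z\geq\dim X$, then $C$ is a fibre of a contraction whose generic fibre is a curve of genus one.
\end{enumerate}
\end{THM}
\begin{proof}
Let $f\colon Y\to\Spec R$ be a contraction with fibre $C$. All closed points of $Y$ lie on $C$, so $Y$ is regular and integral, of dimension $\dim X$. By adjunction, $K_Y\cdot C_i=K_X\cdot C_i$, so $-K_Y$ is $f$-nef. Hence either $f$ is birational, or its generic fibre is a curve of genus zero or one.

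In the first two cases $-K_Y$ is $f$-big, so $f$ is acyclic. By Proposition \ref{prop_acyclic}, $A$ is finite over $Z$ and $\dim Z=\dim\Delta$. If $f$ is birational, its exceptional locus $f^{-1}(\Delta)$ has dimension $\dim\Delta+1\leq\dim X-1$. If the generic fibre has genus zero, then $\Delta=\Spec R$ has dimension $\dim X-1$. In the third case, if $A$ is finite over $Z$, then $\dim Z\geq\dim X$ by Lemma \ref{lem_dim}.

Conversely, if $A$ is finite over $Z$, then a contraction exists by Theorem \ref{thm_contraction}. The three ranges of $\dim Z$ found above are disjoint, so $\dim Z$ determines its type.
\end{proof}

\end{document}
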